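\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Est}{\textnormal{\textsf{Estimate}}}
\newcommand{\Count}{\textnormal{\textsf{Count}}}
\newcommand{\poly}{\mathrm{poly}}

\title{Counting $k$-SAT solutions in the local lemma regime\\ is equivalent to DNF counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider $k$-uniform CNF formulas in which no variable occurs more than $d$ times. In the local lemma regime, their solutions can be approximately counted in time polynomial in $k$ and $d$ and nearly quadratic in the number $n$ of variables, using randomness. We show that both the randomness and the quadratic cost are inherited from counting solutions of unrestricted DNF formulas. For every fixed $\alpha>2$, the regime $k\ge\alpha\log(kd)+6$ has a deterministic FPTAS if and only if \#DNF has one. For every fixed $\alpha>3$, it has a subquadratic randomized algorithm if and only if the Monte Carlo rate can be beaten for DNF formulas.

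The reduction also gives a deterministic algorithm with running time $(n/\eps)^{O(k\log k)}$ whenever $k\ge 2\log(kd)+5$. It runs in quasi-polynomial time for all such $k$ and $d$. The previous exponent was $O(k^2d)$, which can be exponential in $k$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{$(k,d)$-formula} is a CNF formula in which every clause has $k$ distinct variables and every variable occurs in at most $d$ clauses. The Lov\'asz local lemma shows that such a formula is satisfiable when $k$ is somewhat larger than $\log(kd)$. Moitra \cite{Moi19} showed that when $k$ is larger by a constant factor, the number of solutions can be approximated within a factor $\e^{\eps}$. His algorithm is deterministic, but it takes time $(n/\eps)^{O(d^2k^2)}$ on $n$ variables. Feng, Guo, Yin and Zhang \cite{FGYZ} removed $k$ and $d$ from the exponent. For $k\ge 20\log(kd)+60$ they gave a randomized algorithm whose cost is polynomial in $k,d$ and close to quadratic in $n/\eps$.

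Since then the range of parameters has been almost completely determined. Liu, Wang, Yin, Zhang and Zhou \cite{LWYZZ} handle $k\ge 2\log(kd)+O(1)$, and the problem is NP-hard for $k\le 2\log d-O(1)$ \cite{BGGGS}. The running times, however, have kept their original form. The deterministic algorithm of \cite{LWYZZ} takes time $(n/\eps)^{O(k^2d)}$, and the randomized one is quadratic. This leaves two questions. Can a fixed polynomial running time be achieved without randomness? And can it be made subquadratic? For several pairwise spin systems, both questions have recently received positive answers \cite{YZ26,AFFGW,CCLZ}.

In this paper we identify each question with a question about \#DNF, the problem of counting the solutions of an arbitrary DNF formula. By an FPTAS we mean a deterministic algorithm that returns an $\e^\eps$-approximation in time polynomial in the input length and $1/\eps$. In particular, $k$ and $d$ are part of the input.

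\begin{theorem}\label{thm:equiv}
Fix $\alpha>2$ and $\beta\ge 6$, and let $\mathcal R$ be the class of all $(k,d)$-formulas with $k\ge\alpha\log(kd)+\beta$. The following are equivalent.
\begin{enumerate}[label=\textnormal{(D\arabic*)}]
\item There is an FPTAS for the number of solutions of formulas in $\mathcal R$.
\item This number can be approximated within a factor $2$ in deterministic polynomial time.
\item There is an FPTAS for \#DNF.
\end{enumerate}
If $\alpha>3$, then the following two statements are also equivalent to each other.
\begin{enumerate}[label=\textnormal{(R\arabic*)}]
\item For some $c>0$, a randomized algorithm approximates the number of solutions of formulas in $\mathcal R$ within a factor $2$ in time $\poly(k,d)\cdot n^{2-c}$.
\item For some $c>0$, a randomized algorithm estimates the fraction of solutions of any DNF formula with $M$ terms of width at most $w$, to additive error $\eta$, in time $\poly(2^w,M)\cdot\eta^{-(2-c)}$.
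\end{enumerate}
\end{theorem}

Statement (D3) asks for a derandomization of the Karp--Luby algorithm \cite{KLM}, a problem studied since \cite{LV96}. Statement (R2) with $c=0$ is plain Monte Carlo estimation.

Our reduction turns any counting algorithm for unrestricted formulas into one for the local lemma regime. This gives the following unconditional result.

\begin{theorem}\label{thm:quasi}
There is a deterministic algorithm that, given $0<\eps<1$ and a $(k,d)$-formula with $n$ variables and $k\ge2\log(kd)+5$, outputs an $\e^\eps$-approximation to the number of solutions. After reading the input, it takes time
\[
(n/\eps)^{O(\kappa\log\kappa)},\qquad\text{where }\kappa=\min\{k,\log(n/\eps)\}.
\]
\end{theorem}

For fixed $k$ and $d$ we can do much better by using the subexponential-time algorithm for \#$k$-SAT in the recent preprint \cite{Ring26}. We state that result as a hypothesis. Nothing else in this paper depends on it. Let
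\begin{equation}\label{eq:zeta}
\zeta=\zeta(k,d)\triangleq\frac{2\log(kd)+3}{k-2\log(kd)-4}.
\end{equation}

\begin{theorem}\label{thm:fixed}
Fix $k,d$ with $k\ge2\log(kd)+5$. Suppose that the solutions of CNF formulas of width at most $k$ on $N$ variables can be counted deterministically in time $2^{o(N)}$. Then an $\e^\eps$-approximation to the number of solutions of a $(k,d)$-formula can be computed deterministically in time $n(n/\eps)^{\zeta+o(1)}$. If $\zeta\le2$, it can be computed by a randomized algorithm in time $n(\sqrt n/\eps)^{\zeta+o(1)}$.
\end{theorem}

\begin{remark*}
On the class $\mathcal R$ we have
\begin{equation}\label{eq:zetabound}
\zeta\le\max\left\{\frac{2}{\alpha-2},\frac32\right\},
\end{equation}
so the exponent in Theorem~\ref{thm:fixed} does not grow with $k$ or $d$. In the regime of \cite{FGYZ} we have $\zeta<1/9$. For fixed $k,d,\eps$ the two running times are then $O(n^{10/9})$ and $O(n^{19/18})$.

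Our results have two limitations. We do not obtain an unconditional FPTAS for unbounded $k$. Theorem~\ref{thm:equiv} shows that this would require an FPTAS for \#DNF, however large the constant $\alpha$ is. Also, the equivalence is proved only for $\alpha>2$. At $\alpha=2$ our reduction to \#DNF takes time $(n/\eps)^{O(\log(kd))}$.
\end{remark*}

\subsection{Algorithm overview}

We add the clauses one at a time and estimate the probability that each new clause is violated by a uniform solution of the earlier ones. The $2$-tree expansion of \cite{LWYZZ} writes this probability as a rapidly converging signed sum. Each term is a product of reciprocals of similar quantities, which are handled recursively, and one \emph{local} probability.

For a CNF formula, the local probability is a known power of two times the fraction of solutions of a small residual formula. That formula may have short clauses and need not satisfy any local lemma condition. Evaluating it exhaustively is what puts $k^2d$ in the exponent. We use the fact that an \emph{additive} estimate is enough. The required accuracy decreases geometrically down the recursion, so the cost of the estimates and the cost of the recursion do not multiply. If additive error $\eta$ costs $\eta^{-\gamma}$ for unrestricted formulas, then the whole computation has exponent $\max\{\gamma,\zeta\}$ (Lemma~\ref{lem:time}). For randomized counting, we compute accurate estimates for only a random subset of the clauses.

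The converse shows that the residual formulas really are arbitrary. We pad the clauses of any formula with a common block of new variables, and add one guard clause on that block. The padded formula is as deep in the local lemma regime as we wish. The original formula reappears when the guard is violated, which happens with inverse polynomial probability.

\subsection{Related work}

The closest work is \cite{LWYZZ}. The $2$-tree expansion, its truncated recursive evaluation, and the contraction argument that we adapt in Lemma~\ref{lem:error} all come from there. Our account of the expansion follows Jain, Mizgerd and Pham \cite{JMP}, and the clause-by-clause self-reduction goes back to Wang and Yin \cite{WY24}. The algorithms of \cite{LWYZZ,JMP} apply to general constraints given by oracles, whereas we use the explicit formula. Our contributions are the reduction to additive counting with its running time bounds, and the converse reduction.

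Yin and Zhang \cite{YZ26} gave FPTASes with exponents independent of the degree for the hard-core model, the Ising model and colorings. Theorem~\ref{thm:equiv} shows what an extension to $k$-SAT would entail. Subquadratic counting for spin systems was studied in \cite{AFFGW,CCLZ}. Our subsampling of accuracy levels is an instance of multilevel Monte Carlo \cite{Gil08}.

Deterministic algorithms for \#DNF include \cite{LV96,DETT,GMR}. For inverse polynomial error and unrestricted width, they take quasi-polynomial time.

\section{Preliminaries}

\subsection{Notations}

Logarithms are to base $2$, except for $\ln$. Randomized algorithms succeed with probability at least $3/4$. The notation $\widetilde O(\cdot)$ hides powers of $\log(nd/\eps)$. For a formula or a set of clauses $\Psi$, let $\pi(\Psi)$ be the probability that a uniformly random assignment satisfies it.

Let $\Phi=(V,C)$ be a $(k,d)$-formula with $n$ variables and clauses $c_1,\dots,c_m$, so that $m\le nd$. It has $2^n\pi(\Phi)$ solutions. Put
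\[
p\triangleq2^{-k},\qquad D\triangleq kd,\qquad \rho\triangleq16pD^2 .
\]
Until the end of Section~\ref{sec:counting} we assume that $k\ge2\log D+5$. Then
\begin{equation}\label{eq:params}
pD^2\le\frac1{32},\qquad\rho\le\frac12,\qquad\rho^{\zeta}=\frac1{8D^2},\qquad \zeta\le k.
\end{equation}
For $S\subseteq C$, let $G_S$ be the graph on $S$ in which two clauses are adjacent if they share a variable. Balls of radius one and two in $G_S$ have at most $D$ and $D^2$ clauses, respectively.

\subsection{Lov\'asz local lemma}

For $a\in S\subseteq C$, define
\[
r(S,a)\triangleq1-\frac{\pi(S)}{\pi(S\setminus\{a\})}.
\]
This is the probability that $a$ is violated by a uniform solution of $S\setminus\{a\}$. The local lemma, in the form of \cite[Theorem 2.1]{HSS}, says that if $p\le x(1-x)^D$ for some $x\in(0,1)$, then $\pi(S)>0$ and $r(S,a)\le p(1-x)^{-D}$. By \eqref{eq:params} we may take $x=2p$. Hence
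\begin{equation}\label{eq:lll}
0\le r(S,a)\le 2p .
\end{equation}
With $C_j=\{c_1,\dots,c_j\}$, we have
\begin{equation}\label{eq:telescope}
\ln\pi(\Phi)=\sum_{j=1}^m u_j,\qquad\text{where } u_j\triangleq\ln\bigl(1-r(C_j,c_j)\bigr).
\end{equation}

\subsection{The 2-tree expansion}

A \emph{$2$-tree} of $G_S$ is an independent set of $G_S$ that is connected in the square of $G_S$. Let $\mathcal T(S,a)$ be the family of $2$-trees containing $a$. By the bound on connected subgraphs in \cite{BCKL},
\begin{equation}\label{eq:trees}
\bigl|\{T\in\mathcal T(S,a):|T|=t\}\bigr|\le(\e D^2)^{t-1}.
\end{equation}

Given $B$ with $a\in B\subseteq S$, the \emph{growth procedure} starts from the set $\{a\}$. As long as some unexamined clause is at distance exactly two from the current set in $G_S$, it examines the first such clause, and adds it to the set if it belongs to $B$. The output is a member of $\mathcal T(S,a)$.

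For $T\in\mathcal T(S,a)$ we define the following objects.
\begin{itemize}
\item $F_T$ is the set of clauses adjacent to $T$ in $G_S$ that are never examined on input $B=T$.
\item $S_T$ is the set of clauses at distance at least three from $T$ in $G_S$.
\item $\Psi_T$ is the CNF formula obtained from $F_T$ by substituting the unique assignment to the variables of $T$ that violates every clause of $T$. It has at most $D|T|$ clauses, each of width at most $k$.
\item $b_{T,1},\dots,b_{T,\ell_T}$ are the clauses of $S\setminus(S_T\cup\{a\})$, and $S_{T,i}=S_T\cup\{b_{T,1},\dots,b_{T,i}\}$. Note that $\ell_T\le D^2|T|$ and $|S_{T,i}|<|S|$.
\end{itemize}

\begin{proposition}[\cite{LWYZZ}]\label{prop:expansion}
For all $a\in S\subseteq C$,
\[
r(S,a)=\sum_{T\in\mathcal T(S,a)}(-1)^{|T|-1}p^{|T|}\,\pi(\Psi_T)\,A_T,
\qquad\text{where } A_T\triangleq\prod_{i=1}^{\ell_T}\frac1{1-r(S_{T,i},b_{T,i})}.
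\]
\end{proposition}

\begin{proof}
We include the proof for completeness. On input $T\in\mathcal T(S,a)$ the growth procedure outputs $T$. Indeed, if the current set is a proper subset of $T$, then some clause of $T$ is at distance exactly two from it, and that clause has not been examined. The clauses outside $T$ that are never examined in this run are exactly those in $F_T\cup S_T$. A run depends only on which examined clauses lie in the input. Therefore input $B$ produces $T$ if and only if $T\subseteq B\subseteq T\cup F_T\cup S_T$.

Let $v_b$ be the indicator that the clause $b$ is violated. Grouping the sets $B$ by their outputs,
\[
v_a\prod_{b\in S\setminus\{a\}}(1-v_b)=\sum_{a\in B\subseteq S}(-1)^{|B|-1}\prod_{b\in B}v_b
=\sum_{T}(-1)^{|T|-1}\prod_{b\in T}v_b\prod_{b\in F_T\cup S_T}(1-v_b).
\]
The clauses of $T$ have disjoint sets of variables, and $S_T$ shares no variable with $T\cup F_T$. So the term for $T$ has expectation $(-1)^{|T|-1}p^{|T|}\pi(\Psi_T)\pi(S_T)$. Divide by $\pi(S\setminus\{a\})$ and note that $\pi(S_T)/\pi(S\setminus\{a\})=A_T$ by telescoping.
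\end{proof}

\subsection{Counting for unrestricted formulas}

\begin{definition}
An \emph{additive counter} is an algorithm $\Count(\Psi,\eta)$ that, given a CNF formula $\Psi$ and $0<\eta\le1/2$, returns $\pi(\Psi)$ to additive error $\eta$. It has \emph{cost $(\tau,\gamma)$ up to size $M$} if it runs in time $\tau\eta^{-\gamma}$ on all formulas with at most $M$ clauses of width at most $k$.
\end{definition}

The negation of a CNF formula is a DNF formula of the same size, so the two classes are interchangeable for additive error. The next fact is standard \cite{KLM,LV96}.

\begin{lemma}\label{lem:dnf}
\#DNF has an FPTAS if and only if there is a deterministic additive counter that runs in time polynomial in the input length and $1/\eta$.
\end{lemma}

\begin{proof}
A relative approximation of $\pi(\neg\Psi)$ gives an additive approximation of $\pi(\Psi)$. Conversely, let $F=t_1\vee\dots\vee t_M$, where each term is satisfiable. Let $\Psi_i$ be the formula $\neg t_1\wedge\dots\wedge\neg t_{i-1}$ after substituting the assignment that satisfies $t_i$. Then $\pi(F)=\sum_i\pi(t_i)\pi(\Psi_i)$. Estimating each $\pi(\Psi_i)$ to additive error $\eps/M$ gives total error at most $\eps\max_i\pi(t_i)\le\eps\pi(F)$.
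\end{proof}

We also use the pseudorandom generator of De, Etesami, Trevisan and Tulsiani.

\begin{proposition}[\cite{DETT}]\label{prop:dett}
For $w\ge2$ and $0<\eta\le1/2$, there is a polynomial-time computable generator with seed length $O(\log N+w\log w\log(1/\eta))$ that $\eta$-fools all DNF formulas of width $w$ on $N$ variables.
\end{proposition}

Enumerating the seeds gives a deterministic additive counter of cost $(\poly(kM),O(k\log k))$ up to size $M$.

\section{The counting algorithm}\label{sec:counting}

\subsection{The \textsf{Estimate} subroutine}

Algorithm~\ref{alg:est} approximates $r(S,a)$ using an additive counter.

\begin{algorithm}[ht]
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{a set $S\subseteq C$, a clause $a\in S$, and an accuracy $\eta>0$.}
\Output{a number in $[0,2p]$.}
\lIf{$\eta\ge1$}{\Return{$0$}}
\For{each $T\in\mathcal T(S,a)$ whose size $t$ satisfies $\rho^{t-1}>\eta$}{
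$\widehat\pi_T\gets\Count\bigl(\Psi_T,\ \eta/(2\rho^{t-1})\bigr)$\;
$\widehat A_T\gets\prod_{i=1}^{\ell_T}\bigl(1-\Est(S_{T,i},b_{T,i},\eta/\rho^{t})\bigr)^{-1}$\;
}
\Return{the point of $[0,2p]$ closest to $\sum_T(-1)^{|T|-1}p^{|T|}\widehat\pi_T\widehat A_T$}\;
\caption{$\Est(S,a,\eta)$}\label{alg:est}
\end{algorithm}

\begin{lemma}\label{lem:error}
If every call to $\Count$ is correct, then $|\Est(S,a,\eta)-r(S,a)|\le2p\eta$.
\end{lemma}

\begin{lemma}\label{lem:time}
Let $0<\eta<1$ and $L=\lceil\log(1/\eta)\rceil$. Suppose that $\Count$ has cost $(\tau,\gamma)$ up to size $DL$, and put $\bar\gamma=\max\{\gamma,\zeta\}$. Then $\Est(C_j,c_j,\eta)$ runs in time at most $3\bar\tau(2/\eta)^{\bar\gamma}$, where $\bar\tau=\tau+\poly(D,L,\log n)$.
\end{lemma}

\subsection{Analysis of the subroutine}

\begin{proof}[Proof of Lemma~\ref{lem:error}]
For $\eta\ge1$ the claim is \eqref{eq:lll}. For $\eta<1$ we use induction on $|S|$.

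Fix $T\in\mathcal T(S,a)$ of size $t$, and consider the function $\prod_{i=1}^{\ell_T}(1-r_i)^{-1}$ on $[0,2p]^{\ell_T}$. We have $(1-2p)^{-1}\le\e^{3p}$ and $\e^{3pD^2}\le\e^{3/32}<1.1$. So the function is at most $1.1^t$, and each of its partial derivatives is at most $1.1^{t+1}$. We claim that the error contributed by $T$ is at most
\begin{equation}\label{eq:pertree}
t\,(1.1p)^t\cdot\frac{\eta}{\rho^{t-1}} .
\end{equation}

If the algorithm omits $T$, then $\eta/\rho^{t-1}\ge1$. The whole term for $T$ is at most $(1.1p)^t$ in absolute value, so \eqref{eq:pertree} holds. Otherwise, the induction hypothesis and $pD^2=\rho/16$ give
\[
|\widehat A_T-A_T|\le D^2t\cdot1.1^{t+1}\cdot\frac{2p\eta}{\rho^t}\le0.14\,t\cdot1.1^t\cdot\frac{\eta}{\rho^{t-1}} .
\]
Hence the error contributed by $T$ is at most
\[
p^t\Bigl(|\widehat\pi_T-\pi(\Psi_T)|\,\widehat A_T+|\widehat A_T-A_T|\Bigr)
\le\left(\frac12+0.14\,t\right)(1.1p)^t\cdot\frac{\eta}{\rho^{t-1}},
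\]
and \eqref{eq:pertree} holds again.

We now sum \eqref{eq:pertree} using \eqref{eq:trees}. Since $1.1\,\e pD^2/\rho\le3/16$, the total error is at most
\[
1.1\,p\eta\sum_{t\ge1}t\left(\frac3{16}\right)^{t-1}=1.1\left(\frac{16}{13}\right)^2p\eta<1.7\,p\eta .
\]
By \eqref{eq:lll}, projecting onto $[0,2p]$ does not increase the error.
\end{proof}

The unused margin of $0.3p\eta$ covers rounding. Thus all arithmetic can be done with $O(kL)$ bits, where $L$ is as in Lemma~\ref{lem:time} for the initial call.

\begin{proof}[Proof of Lemma~\ref{lem:time}]
Since $\rho\le1/2$, the sizes of the $2$-trees along any branch of the recursion add up to at most $L$. Hence every formula passed to $\Count$ has at most $DL$ clauses. Also, every set $S$ that arises is obtained from $C_j$ by deleting at most $D^2L$ clauses, and we store it as this list.

To list the $2$-trees up to a given size, we follow both outcomes of each examination in the growth procedure, and accept no more clauses once that size is reached. This search has depth at most $D^2L$, and different leaves give different $2$-trees. So the work for each $T$ is $\poly(D,L,\log n)$, apart from the call to $\Count$ and the recursive calls with accuracy less than $1$.

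Keep $L$ and $\bar\tau$ fixed. We show by induction on $|S|$ that a call with accuracy $\eta'<1$ takes time at most $3\bar\tau(2/\eta')^{\bar\gamma}$. For a listed $2$-tree of size $t$ we have $2\rho^{t-1}/\eta'\ge1$. Its non-recursive work, including $\Count$, is therefore at most $\bar\tau(2\rho^{t-1}/\eta')^{\bar\gamma}$. Its recursive work is at most $D^2t\cdot3\bar\tau(2\rho^t/\eta')^{\bar\gamma}$. By \eqref{eq:params} we have $\rho^{\bar\gamma}\le1/(8D^2)$. Using \eqref{eq:trees}, the total is at most
\[
\bar\tau\left(\frac2{\eta'}\right)^{\bar\gamma}\sum_{t\ge1}\left(\frac\e8\right)^{t-1}\left(1+\frac{3t}8\right)
\le3\bar\tau\left(\frac2{\eta'}\right)^{\bar\gamma}.\qedhere
\]
\end{proof}

\subsection{The main algorithm}

\begin{theorem}\label{thm:transfer}
Let $0<\eps<1$ and $L=\max\{1,\lceil\log(8pm/\eps)\rceil\}$. Suppose that $\Count$ has cost $(\tau,\gamma)$ up to size $DL$, and put $\bar\gamma=\max\{\gamma,\zeta\}$.
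\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $\Count$ is deterministic, then $\ln\pi(\Phi)$ can be computed deterministically to additive error $\eps$ in time
\[
\widetilde O\Bigl(n+m\,\bigl(\tau+\poly(D)\bigr)\bigl(1+(8pm/\eps)^{\bar\gamma}\bigr)\Bigr).
\]
\item If $\bar\gamma\le2$, where $\Count$ may be randomized, then a randomized algorithm achieves the same error in time
\[
\widetilde O\Bigl(n+m\,\bigl(\tau+\poly(D)\bigr)\bigl(1+(p\sqrt m/\eps)^{\bar\gamma}\bigr)\Bigr).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $u_j(\eta)=\ln(1-\Est(C_j,c_j,\eta))$. The function $\ln(1-r)$ is $2$-Lipschitz on $[0,2p]$, so Lemma~\ref{lem:error} gives
\begin{equation}\label{eq:uerror}
|u_j(\eta)-u_j|\le4p\eta .
\end{equation}
For (i), output $\sum_ju_j(\eta)$ with $\eta=\eps/(4pm)$. The claim follows from \eqref{eq:telescope}, \eqref{eq:uerror} and Lemma~\ref{lem:time}.

For (ii), define $\delta_{j,\ell}=u_j(2^{-\ell})-u_j(2^{-\ell+1})$ for $1\le j\le m$ and $1\le\ell\le L$. Each value $u_j(2^{-\ell})$ is computed at most once, when it is first needed. For the analysis, imagine that all of them are computed in advance. This would take $\poly(m,1/\eps)$ calls to $\Count$. By taking medians of logarithmically many runs, all these calls are correct with probability at least $0.95$. Condition on values for which this holds. Since $u_j(1)=0$, inequality \eqref{eq:uerror} gives
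\[
|\delta_{j,\ell}|\le12p\,2^{-\ell}\qquad\text{and}\qquad\Bigl|\sum_{j,\ell}\delta_{j,\ell}-\ln\pi(\Phi)\Bigr|\le4pm\,2^{-L}\le\frac\eps2 .
\]

Put $H=100p\sqrt{mL}/\eps$ and $q_\ell=\min\{1,H^24^{-\ell}\}$. The algorithm selects each pair $(j,\ell)$ independently with probability $q_\ell$, and outputs the sum of $\delta_{j,\ell}/q_\ell$ over the selected pairs. The mean of the output is $\sum_{j,\ell}\delta_{j,\ell}$. Only pairs with $q_\ell<1$ contribute to the variance, which is therefore at most
\[
mL\cdot\frac{144p^2}{H^2}=0.0144\,\eps^2 .
\]
By Chebyshev's inequality, the output differs from its mean by more than $\eps/2$ with probability less than $0.06$.

By Lemma~\ref{lem:time}, a selected pair costs $\widetilde O\bigl((\tau+\poly(D))\,2^{\ell\bar\gamma}\bigr)$. Since $\bar\gamma\le2$, we have $q_\ell\le(H2^{-\ell})^{\bar\gamma}$. Summing over the $mL$ pairs gives the stated bound on the expected running time. We stop the algorithm at ten times this bound. The total failure probability is at most $0.05+0.06+0.1<1/4$.
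\end{proof}

\section{The converse reduction}

\begin{lemma}\label{lem:pad}
Fix $\alpha$, $\beta$ and $\mathcal R$ as in Theorem~\ref{thm:equiv}. Let $\Psi$ be a CNF formula with $M$ nonempty clauses of width at most $w$, and let $0<\eta<1$. In time $\poly(2^w,M)\cdot\eta^{-1}\log(2/\eta)$ one can construct two $(k,M+1)$-formulas in $\mathcal R$ such that
\begin{itemize}
\item $2^k\le\poly(2^w,M)$, and each formula has at most $\poly(2^w,M)/\eta$ variables;
\item from factor-$2$ approximations to their numbers of solutions, one can compute $\pi(\Psi)$ to additive error $\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that no clause of $\Psi$ repeats a variable. Let $k$ be the least integer with $k\ge w$ and $k\ge\alpha\log(k(M+1))+\beta$. Then $k\le w+O(\log(2M))$.

Take new variables $y_1,\dots,y_k$. Form $\Phi_0$ by replacing each clause $c$ of $\Psi$, of width $j$, with $c\vee y_1\vee\dots\vee y_{k-j}$. Let
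\[
\Phi_1=\Phi_0\wedge(y_1\vee\dots\vee y_k).
\]
Both formulas are $k$-uniform and have at most $M+1$ clauses, so both lie in $\mathcal R$. An assignment satisfies $\Phi_0$ but not $\Phi_1$ exactly when all the $y_i$ are false and $\Psi$ is satisfied. Thus
\begin{equation}\label{eq:guard}
\pi(\Psi)=2^k\bigl(\pi(\Phi_0)-\pi(\Phi_1)\bigr).
\end{equation}

Let $N=\lceil2^{k+1}/\eta\rceil$. For $i=0,1$, output the conjunction of $N$ copies of $\Phi_i$ on disjoint sets of variables. This formula is in $\mathcal R$ and has at most $N(k+wM)$ variables. Its fraction of solutions is $\pi(\Phi_i)^N$. The $N$-th root of a factor-$2$ approximation to this fraction is within $2^{1/N}-1\le1/N$ of $\pi(\Phi_i)$. By \eqref{eq:guard}, we obtain $\pi(\Psi)$ to within $2^{k+1}/N\le\eta$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Clearly (D1) implies (D2).

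Assume (D2). Given a CNF formula $\Psi$ with $M$ clauses and an error $\eta$, we may assume that no clause is empty. Delete all clauses of width greater than $w=\lceil\log(2M/\eta)\rceil$. This changes $\pi(\Psi)$ by at most $M2^{-w}\le\eta/2$. Apply Lemma~\ref{lem:pad} to the remaining formula with error $\eta/2$. Since $2^w\le4M/\eta$, this is a deterministic additive counter running in polynomial time. Lemma~\ref{lem:dnf} gives (D3).

Assume (D3). By Lemma~\ref{lem:dnf}, there is a deterministic additive counter of cost $(\poly(kM),O(1))$ up to size $M$. By \eqref{eq:zetabound}, $\bar\gamma$ is bounded on $\mathcal R$ by a constant independent of $k$ and $d$. So Theorem~\ref{thm:transfer}(i) gives (D1).

Assume (R1), with $c\le1/2$ without loss of generality. Run the algorithm on the two formulas of Lemma~\ref{lem:pad}, taking medians of a constant number of runs. This takes time $\poly(2^w,M)\cdot\eta^{-(2-c)}$, which proves (R2).

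Finally, assume (R2) and $\alpha>3$. Then for some constant $A\ge1$ we have an additive counter of cost $(O((2^kM)^A),2-c)$ up to size $M$. By \eqref{eq:zetabound}, we may decrease $c$ so that $\zeta\le2-c$ throughout $\mathcal R$. Monte Carlo estimation is a second additive counter, of cost $(\poly(kM),2)$ up to logarithmic factors. Put $x=\sqrt m/\eps$, and apply Theorem~\ref{thm:transfer}(ii) with the better of the two counters. The running time is
\[
\widetilde O\Bigl(n+m\cdot\poly(D)\cdot\bigl(1+\min\{p^2x^2,\ p^{-A}x^{2-c}\}\bigr)\Bigr).
\]
The minimum is at most the weighted geometric mean
\[
(p^2x^2)^{\frac A{A+2}}\,(p^{-A}x^{2-c})^{\frac2{A+2}}=x^{2-\frac{2c}{A+2}} .
\]
With $\eps=1/2$ and $m\le nd$, the running time is $\widetilde O\bigl(\poly(k,d)\cdot n^{2-c/(A+2)}\bigr)$. This proves (R1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
If $4pm\le\eps$, then $|\ln\pi(\Phi)|\le\eps$ by \eqref{eq:lll} and \eqref{eq:telescope}, and we output $2^n$. Otherwise $2^k<4m/\eps\le4nd/\eps$. Since $d\le2^{k/2}$, it follows that
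\[
d\le2^{k/2}<4n/\eps .
\]
Hence $m$ and $D$ are polynomial in $n/\eps$, and $k=O(\kappa)$. Apply Theorem~\ref{thm:transfer}(i) with the counter from Proposition~\ref{prop:dett}. Then $\tau=\poly(n/\eps)$, and $\bar\gamma=O(k\log k)$ by \eqref{eq:params}. The running time is $(n/\eps)^{O(\kappa\log\kappa)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
With $L$ as in Theorem~\ref{thm:transfer}, a formula with at most $DL$ clauses of width at most $k$ has at most $kDL=O_{k,d}(\log(n/\eps))$ variables. By the hypothesis, its solutions can be counted exactly in time $(n/\eps)^{o(1)}$. This is a deterministic additive counter of cost $((n/\eps)^{o(1)},0)$ up to size $DL$, so $\bar\gamma=\zeta$. Since $m=O_{k,d}(n)$, the two bounds follow from the two parts of Theorem~\ref{thm:transfer}.
\end{proof}

\end{document}
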